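# Hilbert's tenth problem for open induction is unsolvable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shepherdson asked in 1964 whether one can decide if a Diophantine equation has a solution in some model of quantifier-free induction. We prove that one cannot. The same holds for every consistent theory containing the induction-free theory PA⁻. More strongly, any two disjoint computably enumerable sets are separated by one Diophantine formula in all discretely ordered rings at once.

## 1. Introduction

A *discretely ordered ring* (DOR) is a commutative ordered ring with no element strictly between 0 and 1. It contains ℤ as a convex subring, whose elements are called *standard*. The models of PA⁻ are the nonnegative parts of DORs. IOpen is PA⁻ with induction for quantifier-free formulas. For a theory $\mathsf T$, let $D_{\mathsf T}$ be the set of Diophantine equations solvable in some model of $\mathsf T$. Integer unknowns are read in arithmetic as differences.

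Hetzl and Wong [HW] model inductive theorem proving as the derivation of a goal from PA⁻ and induction axioms. Their typical goals are universally quantified atomic formulas, and they single out quantifier-free induction as a case used in practice. Whether provability is decidable in this basic case amounts to Shepherdson's problem [S]: is $D_{\mathrm{IOpen}}$ decidable?

**Previous results.**

* Gaifman and Dimitracopoulos [GD] formalized the Matiyasevich–Robinson–Davis–Putnam (MRDP) theorem in $I\Delta_0+\exp$. Hence $D_{\mathsf T}$ is undecidable for its consistent extensions.
* Kaye [K1, K2] lowered this to $IU_1^-$, parameter-free induction for bounded universal formulas. His method also applies to Cook's theory PV (see [J]).
* Wilkie [Wi] characterized the rings that embed in models of IOpen. Van den Dries [vdD] proved that $D_{\mathrm{IOpen}}$ is decidable for equations in two variables. Otero [O] obtained further partial results.
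* Jeřábek [J] proved that $D_Q$ is decidable for Robinson's arithmetic $Q$. He asked whether $D_{\mathrm{PA}^-}$ is decidable [J, Problem 4.3].

We answer the questions of Shepherdson and Jeřábek negatively. To my knowledge both were open.

**Theorem 1.** *Let $A,B\subseteq\mathbb N$ be disjoint computably enumerable (c.e.) sets. There is a polynomial $P\in\mathbb Z[t,x_1,\dots,x_k]$ such that for every $n\in\mathbb N$:*

1. *$P(n,\bar x)=0$ has a solution in ℤ if and only if $n\in A$;*
2. *if $n\in B$, then $P(n,\bar x)=0$ has no solution in any discretely ordered ring.*

**Corollary 2.** *For every consistent $\mathsf T\supseteq\mathrm{PA}^-$, the set $D_{\mathsf T}$ is undecidable. If $\mathsf T$ is c.e., as PA⁻ and IOpen are, it is $\Pi^0_1$-complete. Both statements hold already for the equations $P(n,\bar x)=0$, for one polynomial $P$ independent of $\mathsf T$.*

*Proof.* Take $A,B$ effectively inseparable, and let $B'=\{n:\mathsf T\vdash\forall\bar x\,P(n,\bar x)\ne0\}$. Then $B\subseteq B'$ and $A\cap B'=\emptyset$, so $B'$ is undecidable. If $B'$ is c.e., it is creative and hence $\Sigma^0_1$-complete [Ro]. ∎

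**Corollary 3.** *Consider goals that are universally quantified atomic formulas.*

1. *Given a goal provable in PA, it is undecidable whether quantifier-free induction suffices to prove it. In particular, the problem $\mathrm{ITP}_{\mathrm{Open}}$ of* [HW] *has an undecidable domain.*
2. *Given a goal provable in IOpen, it is undecidable whether PA⁻ already proves it.*

*Proof.* Take the same $A,B$. For a polynomial $g$, consider the goal $P(n,\bar x)^2+g(y,z)^2>0$. PA⁻ proves it when $n\in B$. When $n\in A$, it fails in every model in which $g$ has a zero.

For (1), take $g=y^2-2(z+1)^2$. PA proves that $g$ has no zero, but it has one in Shepherdson's model of IOpen [S].

For (2), take $g=y^2+1-3z$. IOpen proves that $g$ has no zero, using division by 3. But $g$ has a zero in $\mathbb Z[Y,(Y^2+1)/3]$, ordered with $Y$ positive infinite. This ring is discrete, since evaluation at $Y=i$ shows that its constants lie in $\mathbb Z[i]\cap\mathbb Q=\mathbb Z$. ∎

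**Method.** Our equation asserts that $n\in A$ has a witness. A nonstandard witness provides a scale on which logarithms of ring elements can be read as real numbers. We show that Diophantine conditions can force these real numbers into a Cantor set and can multiply them (§§2–4). Their digits can then be made to encode an infinite computation certifying $n\notin B$ (§5). In ℤ the same conditions only have to hold approximately, and they can be met.

Section 6 deduces Theorem 1 with a computable sequence of polynomials in place of $P$. This already settles both questions. Section 7 obtains a single polynomial.

The descent in §3 was suggested by the Arnoux–Rauzy algorithm [AR] and Levitt's thin systems of isometries [L]. Commuting matrices are used to isolate an orbit in Lemma 6; a similar device appears in Gambhir's work on word equations [G]. The Pell congruences are those of J. Robinson [JR], and the tiling is Wang's [Wa]. The only substantial result used without proof in Theorem 1 is the MRDP theorem [M]: every c.e. set has the form $\{n:\exists\bar y\in\mathbb Z^l\ P_A(n,\bar y)=0\}$ for an integer polynomial $P_A$.

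## 2. Real numbers as degrees

Let $R$ be a DOR and $\mathcal O=R[X]/(X^2-3)$. Write its elements as $a+b\sqrt3$, with conjugation $\overline{a+b\sqrt3}=a-b\sqrt3$. Each has a *value* in the real closure of the fraction field of $R$. The value map is a ring homomorphism, not necessarily injective. Equations are meant in $\mathcal O$. Inequalities, absolute values and degrees refer to values.

The sign of $a+b\sqrt3$ is that of $a|a|+3b|b|$. So polynomial equations and inequalities in $\mathcal O$ are quantifier-free conditions over $R$. Below, *formula* means existential formula in the language of ordered rings.

A *unit* will mean an element $u\in\mathcal O$ with $u\bar u=1$ and $u>0$. The units form a group containing $\varepsilon=2+\sqrt3$. Put $\langle u\rangle=u+u^{-1}\in R$.

A *scale* is a pair of units $(e,T)$ with $e\ge2$ and $T\ge e^m$ for all $m\in\mathbb N$. Given a scale, define
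$$\deg y=\inf\{q\in\mathbb Q:|y|\le T^q\}\in[-\infty,+\infty].$$
Degree is monotone in $|y|$. For elements of degree below $+\infty$,
$$\deg(xy)=\deg x+\deg y,\qquad \deg(x+y)\le\max(\deg x,\deg y).$$
Nonzero rationals and $e$ have degree 0. Elements of negative degree are infinitesimal. For units, $\deg\langle u\rangle=|\deg u|$. For positive $x,y$, write $x\sim y$ for $x\le ey\wedge y\le ex$. This implies $\deg x=\deg y$.

**Definition.** Let $S\subseteq\mathbb R^d$, and let $\Phi(e,T,x_1,\dots,x_d)$ be a formula about units.

* $\Phi$ is *sound* for $S$ if, for every scale in every DOR and all units $x_i$ of finite degree, $\Phi$ implies $(\deg x_i)_i\in S$.
* $\Phi$ is *complete* for $S$ if, for every $\xi\in S$ and every real $\eta>0$, it holds over ℤ for all sufficiently large integers $L$ at
$$e=\varepsilon^{\lfloor\eta L\rfloor},\qquad T=\varepsilon^L,\qquad x_i=\varepsilon^{\lfloor\xi_iL\rfloor}.\tag{1}$$
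* $S$ is *enforceable* if some formula is both sound and complete for it.

**Lemma 4.** *Non-strict linear inequalities with rational coefficients are enforceable. If $\Phi,\Phi'$ are sound for $S,S'$, then $\Phi\wedge\Phi'$ is sound for $S\cap S'$, and for $m\in\mathbb N$ the formula*
$$\exists x_d\,(T^{-m}\le x_d\le T^m\wedge\Phi)$$
*is sound for the projection of $S\cap\{|\xi_d|\le m\}$. The same holds with "complete" in place of "sound".*

*Proof.* For integers $a_i,b$, the inequality $\sum a_i\xi_i\le b$ is enforced by $\prod x_i^{a_i}\le eT^b$. The factor $e$ absorbs the bounded rounding errors in (1). The other assertions follow directly from the definition. ∎

We may therefore describe a formula by listing conditions on finitely many real variables with bounded ranges, some existentially quantified. A bounded function with enforceable graph may be substituted into a condition, using an auxiliary variable for its value.

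## 3. A descent that produces a Cantor set

Let $\rho$ be the unique real root of the increasing polynomial $t^3+2t^2+2t-1$. Then $0.35<\rho<0.36$. Put
$$r=\rho^3<\tfrac1{20},\qquad \kappa=\rho^6<\tfrac1{400},\qquad\lambda=(1,\rho,\rho^2).$$
Define
$$M(s_0,s_1,s_2)=(s_1,\ s_2,\ s_0-2s_1-2s_2),$$
so that $M\lambda=\rho\lambda$. Let $\mathcal H\subset\mathbb R^3$ be the open cone of positive triples satisfying all three strict triangle inequalities.

The maps
$$\phi_\pm(t)=\rho t\pm(1-\rho),\qquad\phi_0(t)=\rho^3t$$
send $[-1,1]$ to the disjoint intervals $\pm[1-2\rho,1]$ and $[-r,r]$. For a word $w$ over $\{+,-,0\}$, define $\phi_w$ by $\phi_{wx}=\phi_w\circ\phi_x$. The *weight* $|w|$ counts 1 for each sign and 3 for each 0. Thus $\phi_w$ has slope $\rho^{|w|}$.

An infinite word is the *address* of the point $\bigcap_w\phi_w[-1,1]$, where $w$ runs over its prefixes. These points form a compact set $\Omega$. By disjointness,
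$$\Omega\cap\phi_w[-1,1]=\phi_w(\Omega),\qquad \Omega\cap(r,\tfrac14]=\emptyset.\tag{2}$$
We use four words of weight 6:
$$a_1=00,\qquad b_1={+}{-}{+}0,\qquad a_2=0{+}{+}{+},\qquad b_2={+}{+}{+}{+}{+}{+}.$$
Let $\Omega_0\subseteq\Omega$ consist of the points with address in $\{a_1,b_1\}^\omega\cup\{a_2,b_2\}^\omega$. Note that $0\in\Omega_0$.

**Proposition 5.** *There is a formula $\Delta$ that is complete for $\{(\mu\lambda,\mu t):\mu>0,\ t\in\Omega_0\}$ and sound for the set of $(s,\zeta)\in\mathbb R^3\times\mathbb R$ such that:*

*(a) $M^ns\notin\mathcal H$ for all $n\ge0$;*

*(b) if $s=\mu\lambda$ with $\mu>0$, then $\zeta\in\mu\Omega$.*

*Proof.* The formula $\Delta(e,T,x_0,x_1,x_2,y)$ says that there are units $u_i\sim x_i$ and $z\sim y$, elements $F_0,F_1,F_2\in R$, and $G,H\in\mathcal O$ such that
$$F_0\langle u_1u_2\rangle+F_1\langle u_0u_2\rangle+F_2\langle u_0u_1\rangle=2,\qquad |F_i|\le u_i,\tag{3}$$
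and, for one choice of sign,
$$\pm F_0=z(1+G+\bar H),\qquad |G|,|H|\le\tfrac13.\tag{4}$$
Informally, (4) says that $F_0$ has digit $\pm1$ at position $z$.

**The recurrences.** The following relations can be solved in either direction in any commutative ring, provided the $u_n$ are invertible:
$$u_n=u_{n+1}^2u_{n+2}^2u_{n+3},\qquad
F_n=-\Big\langle\frac{u_n}{u_{n+1}}\Big\rangle F_{n+1}-\Big\langle\frac{u_n}{u_{n+2}}\Big\rangle F_{n+2}-F_{n+3}.\tag{5}$$
Put
$$E_n=F_n\langle u_{n+1}u_{n+2}\rangle+F_{n+1}\langle u_nu_{n+2}\rangle+F_{n+2}\langle u_nu_{n+1}\rangle.$$
From $\langle x\rangle\langle y\rangle=\langle xy\rangle+\langle x/y\rangle$ we get
$$\langle u_0u_2\rangle=\langle u_0/u_1\rangle\langle u_1u_2\rangle-\langle u_2u_3\rangle,\qquad
\langle u_0u_1\rangle=\langle u_0/u_2\rangle\langle u_1u_2\rangle-\langle u_1u_3\rangle.$$
Substitution gives $E_0=-E_1$, and likewise $E_n=-E_{n+1}$.

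Define $U_\emptyset=1$, $U_{w0}=U_w$ and $U_{w\pm}=U_w(u_{|w|}/u_{|w|+1})^{\pm1}$. Then (5) gives
$$U_wF_{|w|}=-\sum_{x\in\mathcal X}U_{wx}F_{|wx|},\qquad\mathcal X=\{+,\ -,\ {+}{+},\ {-}{-},\ 0\}.\tag{6}$$

**Soundness.** Suppose $\Delta$ holds for a scale. Extend the sequences by (5). All $u_n$ are units, all $F_n$ lie in $R$, and $E_n=\pm2$. Put $s_n=\deg u_n$ and $\zeta=\deg z$, so that $(s_n,s_{n+1},s_{n+2})=M^ns$.

If $s_0,\dots,s_k>0$, then
$$\deg F_j\le s_j\qquad(j\le k).\tag{7}$$
For $j\le2$ this follows from (3). Inductively, $E_{n+1}=\pm2$ shows that $F_{n+3}\langle u_{n+1}u_{n+2}\rangle$ has degree at most $s_{n+1}+s_{n+2}+s_{n+3}$. This gives the next case.

(a) Suppose $M^ns\in\mathcal H$. Then $s_0,\dots,s_{n+2}>0$ by (5). By (7) and the triangle inequalities,
$$X=\frac{F_n}{u_{n+1}u_{n+2}}+\frac{F_{n+1}}{u_nu_{n+2}}+\frac{F_{n+2}}{u_nu_{n+1}}\in\mathcal O$$
is infinitesimal. But $X+\bar X=E_n=\pm2$, so $X=\pm1+b\sqrt3$ with $b\in R$. Then $0<|b|<1$, contradicting discreteness.

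(b) Suppose $s=\mu\lambda$ with $\mu>0$, and $\zeta\notin\mu\Omega$. Then $s_n=\mu\rho^n$ and $\deg U_w=\mu\phi_w(0)$. The interval
$$I_w=[\deg U_w-s_{|w|},\ \deg U_w+s_{|w|}]=\mu\phi_w[-1,1]$$
meets $\mu\Omega$ and has length $2\mu\rho^{|w|}$. It therefore misses $\zeta$ whenever $|w|$ is large enough.

Apply (6) finitely many times to write $F_0/z$ as a sum of terms $\pm U_wF_{|w|}/z$ with $\zeta\notin I_w$. By (7), such a term is infinitesimal if $I_w$ lies to the left of $\zeta$. Its conjugate is infinitesimal if $I_w$ lies to the right. Subtracting $G+\bar H$ in (4), we obtain
$$1=X+\bar Y\qquad\text{with }X,Y\in\mathcal O,\quad |X|,|Y|<\tfrac12.$$
Then $X+\bar X=1+X-Y$ lies strictly between 0 and 2. It also belongs to $2R$, a contradiction.

**Completeness.** Fix $\mu>0$, $t\in\Omega_0$ and $\eta>0$. Let $N$ be a positive multiple of 6. In $\mathbb Z[v,v^{-1}]$, solve (5) downwards from
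$$(u_N,u_{N+1},u_{N+2})=(v,1,1),\qquad(F_N,F_{N+1},F_{N+2})=(1,0,0).$$
Then $E_0=E_N=2$. Write $u_n=v^{m_n}$, so that $m_0>\dots>m_N=1$. By induction, for $n\le N$ the Laurent polynomial $F_n$ is invariant under $v\mapsto v^{-1}$ and has all its exponents in $(-m_n,m_n)$.

Write $U_w=v^{\pi(w)}$. Expanding by (6) until the weight is at least $N$ gives
$$F_0=\sum_{|w|=N}c(w)\,v^{\pi(w)}.$$
Here $c(w)$ counts the factorizations of $w$ into members of $\mathcal X$, with sign $(-1)^k$ for $k$ factors.

These exponents are distinct. Indeed, if $|w|=N$ and $p$ is a prefix of $w$ of weight $n$, telescoping gives
$$|\pi(w)-\pi(p)|<m_n.\tag{8}$$
So, according as the letter after $p$ is $\pm$ or 0, the difference $\pi(w)-\pi(p)$ lies in $\pm(m_n-2m_{n+1},\,m_n)$ or in $(-m_{n+3},m_{n+3})$. These three intervals are disjoint because $m_n-2m_{n+1}\ge m_{n+3}\ge0$.

Up to sign, $c(w)$ is a product over the maximal runs of equal signs in $w$. A run of length $l$ contributes $c_l$, where $c_0=1$, $c_1=-1$ and $c_l=-c_{l-1}-c_{l-2}$. This is the periodic sequence $1,-1,0,1,-1,0,\dots$.

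Let $w$ be the prefix of weight $N$ of the address of $t$. Each of its runs has length 1 or a multiple of 3, so $c(w)=\pm1$. Hence
$$\pm F_0=v^{\pi(w)}\big(1+G(v)+H(v^{-1})\big),\qquad G,H\in v^{-1}\mathbb Z[v^{-1}].$$

The matrix $M^{-1}$ is nonnegative and primitive, with positive eigenvector $\lambda$. By Perron–Frobenius, $m_n/m_0\to\rho^n$ as $N\to\infty$, for each fixed $n$. Thus $\pi(p)/m_0\to\phi_p(0)$ for each fixed prefix $p$, and (8) gives $\pi(w)/m_0\to t$. Fix $N$ so large that
$$\mu\,|m_i/m_0-\rho^i|<\eta/2\quad(i\le2),\qquad\mu\,|\pi(w)/m_0-t|<\eta/2.$$

Now substitute $v=\varepsilon^{\lfloor\mu L/m_0\rfloor}$ and put $z=v^{\pi(w)}$. The $F_i$ become integers, since they are fixed by conjugation. As $L\to\infty$, the values of $G$, $H$ and $F_i/u_i$ tend to 0. Also $u_i\sim x_i$ and $z\sim y$ for large $L$, by the choice of $N$. So $\Delta$ holds. ∎

## 4. Arithmetic on a Cantor set

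**Lemma 6.** *On bounded ranges, linear equations and non-strict linear inequalities with coefficients in $\mathbb Q(\rho)$ are enforceable.*

*Proof.* We first enforce $\{\mu\lambda:1\le\mu\le m\}$ for a positive integer $m$.

The eigenvalues of $M$ are $\rho$ and a nonreal pair $\theta,\bar\theta$ with $|\theta|=\rho^{-1/2}$. Choose real-linear coordinates $(\alpha,\beta)\in\mathbb R\times\mathbb C$ in which $\lambda=(1,0)$ and $M(\alpha,\beta)=(\rho\alpha,\theta\beta)$. The coordinate $\alpha$ is a positive multiple of $s_0/\rho+(2+\rho)s_1+s_2$, so it is positive on $\mathcal H$. The algebra $\mathbb R[M]$ acts as $\mathbb R\times\mathbb C$, and $\mathbb Q[M]$ is dense in it.

For each $\beta\ne0$, some element of $\mathbb Q[M]$ therefore sends $(1,\beta)$ into the open cone $\mathcal H$. Any such element sends $\lambda$ to a positive multiple of $\lambda$. By compactness, we can choose finitely many such elements $Q_1,\dots,Q_l$ so that every $(1,\beta)$ with $1\le|\beta|\le|\theta|/\rho$ is sent into $\mathcal H$ by some $Q_i$.

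Choose a closed rational box $W$ in the plane $s_0=1$ that contains $\lambda$ and on which $|\beta|<\alpha$. Impose
$$1\le s_0\le m,\qquad s\in s_0W,\qquad \Delta\text{ at }(Q_is,0)\text{ for every }i.$$
By Proposition 5 this is complete for the desired segment. For soundness, suppose $s$ has $\beta\ne0$. Each application of $M$ multiplies $|\beta|/\alpha$ by $|\theta|/\rho>1$. So for some $n\ge0$ and some $i$,
$$M^nQ_is=Q_iM^ns\in\mathcal H,$$
contrary to Proposition 5(a).

Since $\rho\xi=\rho(\xi+m)-\rho m$, multiplication by $\rho$ is now enforceable on every bounded range. A linear condition over $\mathbb Q(\rho)$ is a rational linear condition on the numbers $\rho^j$ and $\rho^j\xi_i$ with $j\le2$. ∎

For $X\subseteq\mathbb N$, put $[X]=\sum_{j\in X}\kappa^j$, and let $C=\{[X]:X\subseteq\mathbb N\}\subset[0,2]$. Since $\kappa<1/400$, for integers $d_i$ with $|d_i|\le100$ and $d_j\neq0$ we have
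$$\Big|\sum_{i\ge j}d_i\kappa^i\Big|\ge\kappa^j/2.\tag{9}$$
In particular, equations between series with digits in $[0,100]$ hold digit by digit. Also, two elements of $C$ whose digits agree below position $j$ differ by at most $2\kappa^j$.

**Lemma 7.** *The set $\{(\mu,x):1\le\mu\le5,\ x\in\mu C\}$ is enforceable.*

*Proof.* The set $K=(1-\kappa)C$ is the attractor of
$$f_a(y)=\kappa y,\qquad f_b(y)=\kappa y+1-\kappa.$$
It is symmetric under $y\mapsto1-y$. Put
$$\psi_1(y)=y/2,\qquad\psi_2(y)=(r+y)/(1+r).$$
Squaring $\rho^3+2\rho=1-2\rho^2$ gives $\kappa=1-8\rho^2$. Hence
$$\phi_{b_1}(0)=(1-\rho)(1-\rho+\rho^2)=4\rho^2=(1-\kappa)/2.$$
Also $\phi_{a_1}(0)=0$, $\phi_{a_2}(0)=r(1-r)$ and $\phi_{b_2}(0)=1-\kappa$. All four maps have slope $\kappa=r^2$, so
$$\psi_i\circ f_a=\phi_{a_i}\circ\psi_i,\qquad\psi_i\circ f_b=\phi_{b_i}\circ\psi_i.\tag{10}$$
Thus $\psi_i(K)\subseteq\Omega_0$. Conversely, let
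$$Y=\{y\in[0,1]:\psi_i(y),\ \psi_i(1-y)\in\Omega\text{ for }i=1,2\}.$$
If $\kappa<y\le1/5$, then $r<\psi_2(y)<1/4$. If $1/5\le y\le1/2$, then $r<\psi_1(y)\le1/4$. By (2) and symmetry, $Y\subseteq f_a[0,1]\cup f_b[0,1]$.

Now (2), (10) and the identity $1-f_a(y)=f_b(1-y)$ give $Y\subseteq f_a(Y)\cup f_b(Y)$. Iterating, $Y\subseteq K$.

Put $y=(1-\kappa)x/\mu$. Impose $1\le\mu\le5$ and $0\le\mu y\le\mu$, together with $\Delta$ at the four points
$$(\mu\lambda,\ \mu\psi_i(y)),\qquad(\mu\lambda,\ \mu\psi_i(1-y)).$$
All these expressions are $\mathbb Q(\rho)$-linear in $(\mu,x)$, so Lemma 6 applies. Soundness follows from $Y\subseteq K$, and completeness from $\psi_i(K)\subseteq\Omega_0$. ∎

**Lemma 8.** *The set $\{(x,y,xy):x,y\in C\}$ is enforceable.*

*Proof.* Impose $x,y\in C$, $0\le z\le2$, and
$$x+jz\in(1+jy)C\qquad(j=1,2).$$
These hold when $z=xy$. Suppose they hold with $z\ne xy$. Then
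$$\xi_j=\frac{x+jz}{1+jy}=x+\frac{j(z-xy)}{1+jy}\qquad(j=0,1,2)$$
are distinct points of $C$, and
$$\frac{\xi_1-\xi_0}{\xi_2-\xi_0}=\frac{1+2y}{2+2y}\in\big[\tfrac12,\tfrac56\big].$$
So their mutual distances are within a factor 6 of one another.

Let $k$ be the first position at which their digits do not all agree. Two of the points still agree there. One distance is thus at most $2\kappa^{k+1}$, while another is at least $\kappa^k/2$. The ratio exceeds 100, a contradiction. ∎

## 5. Encoding an infinite computation

For an integer $c\ge1$, put $J_c=\{c\,8^k:k\in\mathbb N\}$.

**Lemma 9.** *The singleton $\{[J_c]\}$ is enforceable.*

*Proof.* Impose $x_i,g_i\in C$ and $x_i\le2\kappa$ for $i=0,1,2$, together with
$$x_0^2=x_1+2g_1,\qquad x_1^2=x_2+2g_2,\qquad x_2^2+\kappa^c=x_0+2g_0.$$
Different unordered pairs of powers of 8 have different sums. Hence there is a solution with $x_i=[J_{2^ic}]$.

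Suppose there are two solutions, the second marked by primes. Let $j$ be the first position where any of their digits differ, and choose $i$ such that $x_i$ or $g_i$ differs there. By (9),
$$|(x_i+2g_i)-(x_i'+2g_i')|\ge\kappa^j/2.$$
With indices modulo 3, the left side equals $|x_{i-1}^2-x_{i-1}'^{\,2}|\le4\kappa\cdot2\kappa^j$. This is a contradiction. ∎

**Proposition 10.** *For every c.e. set $B$ there is an enforceable set*
$$Z\subseteq\{0\}\cup\{\kappa^{8^a+3}:a\in\mathbb N\}$$
*such that $\kappa^{8^{n+3}+3}\in Z$ if and only if $n\notin B$.*

*Proof.* **Tiles.** Take a deterministic Turing machine with a one-way tape that halts on input $n$ exactly when $n\in B$. Write configurations as infinite strings, with the state included in the scanned symbol. Arrange that the initial configuration is
$$\vdash\ h\ 1^{n+1}\ \#\ 0\,0\,0\cdots,$$
where $h$ carries the initial state and the marker $\vdash$ is never visited. Each symbol at a positive position is determined by three symbols of the preceding configuration.

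A tile is a triple of symbols containing no halting state, either flagged or unflagged. Only triples occurring in initial configurations may be flagged. A tiling of $\mathbb N^2$ must obey these rules.

* The corner tile is the flagged triple $(\vdash,h,1)$.
* Horizontal neighbours overlap in two symbols and have the same flag.
* A tile above another is unflagged. Its middle symbol is the one computed from the lower triple, and it starts with $\vdash$ if the lower tile does.

Let $t_\#$ be the flagged triple $(\#,0,0)$. In any tiling it occurs at most once, and only in row 0. If it occurs at $(n+3,0)$, the rows are the successive configurations on input $n$. So such a tiling exists exactly when $n\notin B$.

**The grid.** Put $\gamma(a,b)=8^a+3\cdot8^b$ and $\Gamma=\gamma(\mathbb N^2)$. The map $\gamma$ is injective, so $[\Gamma]=[J_1][J_3]$. Moreover,
$$\begin{aligned}\gamma(a',b')-\gamma(a,b)\in J_7&\iff(a',b')=(a+1,b),\\ \gamma(a',b')-\gamma(a,b)\in J_{21}&\iff(a',b')=(a,b+1).\end{aligned}\tag{11}$$
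To see this, write the two conditions as
$$8^a+8^{k+1}+3\cdot8^b=8^{a'}+8^k+3\cdot8^{b'},$$
$$8^a+3(8^b+8^{k+1})=8^{a'}+3(8^{b'}+8^k).$$
On each side, the coefficient of a power of 8 has the form $i+3i'\le7$ with $0\le i,i'\le2$. There are no carries, and each digit determines $(i,i')$. So the terms with coefficient 1 and those with coefficient 3 match separately, which proves (11).

**The equations.** For each tile $t$, introduce a variable $x_t=[X_t]\in C$. Require that $\sum_tx_t=[\Gamma]$ and that all partial sums, in a fixed order, lie in $C$. By (9), this says exactly that the sets $X_t$ partition $\Gamma$. For the corner tile $t$, require $x_t-\kappa^4\in C$. This says $\gamma(0,0)\in X_t$.

A positive integer $m$ has at most six representations as a sum of one element from each of $J_1,J_3,J_c$. Indeed, the largest summand lies in $[m/3,m]$, which contains at most one element of each set. That gives three choices, and similarly there are at most two for the next summand.

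Consequently the product series $[X_t][J_c]$ has coefficients at most 6. By (9), the condition
$$\exists y_1,\dots,y_6\in C:\qquad x_t[J_c]+6x_{t'}=y_1+\dots+y_6$$
holds exactly when $(X_t+J_c)\cap X_{t'}=\emptyset$. Impose it with $c=7$ for every forbidden horizontal pair $(t,t')$, and with $c=21$ for every forbidden vertical pair.

By (11), the solutions describe exactly the tilings. All the conditions are enforceable by Lemmas 6–9. Let $Z$ be the projection to the variable $x_{t_\#}$. ∎

Let $\Theta_n(e,T)$ be the formula for the conditions "$\xi\in Z$ and $\xi=\kappa^{8^{n+3}+3}$", with $\xi\in[0,1]$ existentially quantified. It is computable from $n$, because only one linear equation $\xi=a+b\rho+c\rho^2$ varies. It has two properties.

**(S)** If $n\in B$, then $\Theta_n$ fails for every scale in every DOR.

**(C)** If $n\notin B$, then for every $\eta>0$ it holds over ℤ at (1) for all large $L$.

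## 6. The negative solution of Shepherdson's problem

Define polynomials by $V_0=0$, $V_1=1$ and $V_{j+1}(a)=aV_j(a)-V_{j-1}(a)$. Then $V_{j+1}$ is monic of degree $j$. Induction gives $V_j^2-aV_jV_{j+1}+V_{j+1}^2=1$ and
$$V_j\equiv j\pmod{a-2},\qquad 8V_{j+1}-V_j\equiv8^{j+1}\pmod{8a-65}.\tag{12}$$
Let $\Pi(m,a,p,q)$ be the formula
$$0\le m<a-2,\qquad0\le p<q,\qquad p^2-apq+q^2=1,\qquad a-2\mid p-m.$$
For integers $m\ge0$ and $a>m+2$, it holds with $p=V_m(a)$ and $q=V_{m+1}(a)\le a^m$.

**Lemma 11.** *Suppose $\Pi(m,a,p,q)$ holds in a DOR, $a$ is nonstandard, and $q\le(a-1)^k$ for some standard $k$. Then $m$ is standard and $(p,q)=(V_m(a),V_{m+1}(a))$.*

*Proof.* If $p>0$, put $p'=ap-q$. Then $p'q=p^2-1$, so $0\le p'<p$. The pair $(p',p)$ satisfies the same quadratic equation, and $q>(a-1)p$. After at most $k$ such steps we reach $(0,1)$. Hence $(p,q)=(V_j(a),V_{j+1}(a))$ for a standard $j$. By (12), $j\equiv m\pmod{a-2}$. Both lie in $[0,a-2)$, so $j=m$. ∎

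Let $P_A$ define $A$ as in the MRDP theorem. Let $\Sigma_n$ assert that there are ring elements $\bar y,w,a,p,q$ and units $e,T$ with
$$\begin{gathered}P_A(n,\bar y)=0,\qquad w=\sum y_i^2,\qquad\Pi(w,a,p,q),\\ 2\le e\le a-1,\qquad q\le T,\qquad\Theta_n(e,T).\end{gathered}\tag{13}$$

**$\Sigma_n$ holds in ℤ exactly when $n\in A$.** The first conjunct gives one direction. Conversely, suppose $n\in A$. Fix an integer witness $\bar y$, and thus $w$. Take $e,T$ from (1) with $\eta=1/(w+1)$, and put
$$a=\lceil e\rceil+1,\qquad p=V_w(a),\qquad q=V_{w+1}(a).$$
For large $L$ we have $e\ge2$, $a>w+2$ and $q\le a^w\le T$. Since $n\notin B$, property (C) gives $\Theta_n(e,T)$.

**If $n\in B$, then $\Sigma_n$ fails in every DOR.** Suppose (13) holds. If $w$ were standard, then $\bar y$ would be standard and $n$ would lie in $A$. So $w$ and $a$ are nonstandard. By Lemma 11,
$$T\ge q>(a-1)^k\ge e^k\qquad\text{for all }k\in\mathbb N.$$
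Thus $(e,T)$ is a scale, contradicting (S).

**Reduction to one equation.** Over DORs, every formula can be written using only existential quantifiers, conjunction, disjunction, and atoms $f=0$ and $f\ge0$. Replace each $f\ge0$ by the assertion that $f$ is a sum of four squares. The new formula implies the old one in every DOR, and is equivalent to it in ℤ by Lagrange's theorem. Combine the equations using sums of squares and products.

This proves Theorem 1 with a computable sequence of polynomials $P_n(\bar x)$ in place of $P(n,\bar x)$. That suffices for Corollary 3, and for Corollary 2 apart from its last sentence.

## 7. A single polynomial

It remains to find one formula $\Theta(n,e,T)$ that satisfies (S) and (C) for each standard $n$. For this we must convert a standard ring element into a degree. We use the recurrences
$$\tau_{j+1}\tau_{j-1}=\sigma_j^2+d^2\tau_j^2,\qquad
\sigma_{j+1}\tau_{j-1}+\sigma_{j-1}\tau_{j+1}=j\,d^2\sigma_j\tau_j.\tag{14}$$
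In an ordered field with $d>0$, two consecutive pairs $(\sigma_j,\tau_j)$ with $\tau_j>0$ determine all the others, and all $\tau_j$ are positive. For $y_j=\sigma_j/\tau_j$ we have
$$|y_{j+1}+y_{j-1}|=\frac{|j|\,d^2|y_j|}{y_j^2+d^2}\le|j|\,d,\qquad
\frac{\tau_{j+1}}{\tau_j}=(y_j^2+d^2)\frac{\tau_j}{\tau_{j-1}}.\tag{15}$$

This is a form of the discrete Painlevé II equation. The next lemma expresses its singularity confinement [GRP], in the style of the Laurent phenomenon [FZ]. We will exploit the vanishing of the coefficient $j$ at $j=0$.

**Lemma 12.** *Let $\mathcal A$ be a subring of the field containing ℚ, $d$ and $d^{-1}$. Suppose the pairs with indices $j-1,j,j+1$ lie in $\mathcal A$, and that $\sigma_j,\tau_j$ generate the unit ideal.*

1. *If one of the pairs with indices $j\pm2$ lies in $\mathcal A$, so does the other.*
2. *If $j\ne0$, each of the pairs with indices $j\pm1$ generates the unit ideal.*

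*Proof.* Write $\sigma=\sigma_j$, $\tau=\tau_j$ and $h=\tau_{j+1}\tau_{j-1}=\sigma^2+d^2\tau^2$. Then $h$ and $\tau$ generate the unit ideal, so $\mathcal A[1/h]\cap\mathcal A[1/\tau]=\mathcal A$. Put
$$y_\pm=y_{j\pm1}\in\mathcal A[1/h],\qquad w_\pm=\tau_{j\pm2}/\tau_{j\pm1}^2,\qquad v_\pm=\sigma_{j\pm2}/\tau_{j\pm1}^2.$$
By (14),
$$y_++y_-=jd^2\sigma\tau/h,\qquad\tau w_\pm=y_\pm^2+d^2,\qquad\tau v_\pm+\sigma w_\pm=(j\pm1)d^2y_\pm.$$
Subtraction gives
$$w_+-w_-=jd^2\sigma(y_+-y_-)/h,\qquad v_+-v_-=jd^4\big(\sigma+\tau(y_+-y_-)\big)/h.$$
So if one of the pairs $j\pm2$ lies in $\mathcal A$, the other lies in $\mathcal A[1/h]$. It also lies in $\mathcal A[1/\tau]$ by (14). This proves (1).

A maximal ideal containing either of the pairs $j\pm1$ contains both right sides of (14). If $j\ne0$, it then contains $\sigma\tau$ and $\sigma^2+d^2\tau^2$, hence both $\sigma$ and $\tau$. This proves (2). ∎

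**Proposition 13.** *There is a formula $\Lambda(m,d,k)$, with further free variables $e,T$, such that for every standard $m\ge1$:*

1. *for any scale in any DOR, $\Lambda(m,d,k)$ implies $\deg d=1/m$ and $k=8^m$;*
2. *for every $\eta>0$, $\Lambda(m,\lfloor T^{1/m}\rfloor,8^m)$ holds over ℤ at (1) for all large $L$.*

*Proof.* The formula asserts that there are ring elements $p,q,\alpha,\beta$ and four pairs $(\sigma_j,\tau_j)$, indexed by $j=m-1,\dots,m+2$, such that:

* $\Pi(m,d,p,q)$ and $q\sim T$;
* the four $\tau_j$ are positive, and (14) holds for $j=m,m+1$;
* $0<\alpha\sigma_m+\beta\tau_m\le e$;
* $|\sigma_j|\le ed\,\tau_j$ for $j=m,m+1$, and $\tau_{m+1}\sim T^2\tau_m$;
* $0\le k\le e$ and $8k\equiv8q-p\pmod{8d-65}$.

This is one formula in which $m$ is a variable.

(1) We have $d>3$, so $\deg d\ge0$. Suppose $\deg d=0$. Let $\mathcal A$ be the ring of fractions $x/c$ with $x,c\in R$ and $\deg c=0$. It contains ℚ and $d^{-1}$. Its nonzero elements have nonnegative degree, and $\sigma_m,\tau_m$ generate its unit ideal.

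Extend the sequences by (14) in the fraction field of $R$. Apply Lemma 12 for $j=m,m-1,\dots,1$. The pairs with indices down to $-1$ lie in $\mathcal A$, and $\sigma_1,\tau_1$ generate the unit ideal. At $j=0$, (14) reads $\sigma_1\tau_{-1}=-\sigma_{-1}\tau_1$. Hence $\tau_{-1}/\tau_1\in\mathcal A$.

On the other hand, (15) gives $\deg y_j\le0$ for all $j$, and so $\deg(y_j^2+d^2)=0$. Every ratio $\tau_{j+1}/\tau_j$ therefore has degree 2. Thus $\tau_{-1}/\tau_1$ has degree $-4$, a contradiction.

So $\deg d>0$. Since $\deg q=1$, Lemma 11 gives $(p,q)=(V_m(d),V_{m+1}(d))$. Hence $\deg d=1/m$. By (12), the element $8d-65$ of positive degree divides $8k-8^{m+1}$, which has degree at most 0. So $k=8^m$.

(2) Solve (14) in $\mathbb Q(d)$, ordered with $d$ positive infinite, starting from $\sigma_0=\tau_0=\sigma_1=\tau_1=1$. The pairs with indices $-1$ and $2$ are polynomials. Apply Lemma 12 for $j=1,2,\dots$ with $\mathcal A=\mathbb Q[d,d^{-1}]$. For $j\ge0$, each pair lies in $\mathcal A$ and generates the unit ideal.

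By induction from (14), these functions are regular at $d=0$, with $\tau_j(0)=1$ and $\sigma_j(0)=\pm1$. So $\sigma_j,\tau_j$ are coprime polynomials in $\mathbb Q[d]$. The recurrences are homogeneous, so we may multiply the four required pairs by a common positive integer to put them in $\mathbb Z[d]$. Then there are $\alpha,\beta\in\mathbb Z[d]$ for which $\alpha\sigma_m+\beta\tau_m$ is a positive integer constant.

By (15), as $d\to+\infty$ we have $y_j=O(d)$ and $\tau_{m+1}/\tau_m\asymp d^{2m}$. Substitute $d=\lfloor T^{1/m}\rfloor$, $p=V_m(d)$, $q=V_{m+1}(d)$ and $k=8^m$. The congruences hold by (12). Since $e\to\infty$, the inequalities hold for large $L$. ∎

**End of the proof of Theorem 1.** Let $\Phi_Z$ enforce the set $Z$ of Proposition 10. Let $\Theta(n,e,T)$ assert that there are ring elements $N,k,k',k'',d_1,\dots,d_4$ and a unit $x$ with
$$\begin{gathered}\Lambda(n+3,d_1,N),\quad\Lambda(N,d_2,k),\quad\Lambda(k^5,d_3,k'),\quad\Lambda(k^2,d_4,k''),\\ d_3\le ex,\qquad x\le ed_4,\qquad\Phi_Z(e,T,x).\end{gathered}$$
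For standard $n$ and any scale, Proposition 13 gives in turn
$$N=8^{n+3},\qquad k=8^N,\qquad\deg x\in Z\cap[8^{-5N},8^{-2N}].$$

We have $8^{-4}<\kappa<8^{-2}$ and $N\ge512$. Hence the interval $[8^{-5N},8^{-2N}]$ contains $\kappa^{N+3}$. It contains no other number $\kappa^{8^a+3}$: those with $a\ge n+4$ are below $8^{-16N}$, and those with $a\le n+2$ exceed $8^{-N/2-12}$. So $\kappa^{N+3}\in Z$, which means $n\notin B$. This proves (S).

Property (C) follows from Proposition 13(2) and the completeness of $\Phi_Z$ at $\kappa^{N+3}$.

Use $\Theta(n,e,T)$ in (13). This gives a single formula in the variable $n$, and the reduction at the end of §6 turns it into the required polynomial $P$. ∎
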